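\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ft}{\widehat}
\newcommand{\ep}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[Zeros with multiplicity below the degree]{Zeros of primitive $L$-functions with multiplicity below the degree via fractional powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\mathrm{GL}_m/\Q$ with $m\ge 2$. Under GRH, we prove that a positive proportion of the zeros of $L(s,\pi)$ have multiplicity strictly less than $m$. For $m=4$ we prove, again under GRH, that a positive proportion of the zeros of the Dirichlet twists of $L(s,\pi)$ are simple. Both results come from a cubic inequality for the spectrum of a fractional power of the $L$-function. We also show that for $m\ge5$ the known correlations of all levels are compatible with the absence of simple zeros.
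\end{abstract}

\maketitle

\section{Introduction}

Fix $m\ge2$ and a unitary cuspidal automorphic representation $\pi$ of $\mathrm{GL}_m/\Q$. We write $\rho=1/2+i\gamma$ for a nontrivial zero of $L(s,\pi)$ and $m_\rho$ for its multiplicity, so the Generalized Riemann Hypothesis (GRH) says that every $\gamma$ is real. Counting zeros with multiplicity, put
\[
N(T,\pi)=\sum_{0\le\gamma\le T}1\sim\frac{m}{2\pi}T\log T,
\qquad
Z_n(T,\pi)=\sum_{\substack{0\le\gamma\le T\\ m_\rho\le n-1}}1 .
\]
Almost all zeros are expected to be simple. In a given degree, the first question is therefore how small $n$ can be taken in the estimate $Z_n(T,\pi)\gg N(T,\pi)$.

The standard tool is the correlation asymptotic of Montgomery \cite{Mon}, Hejhal \cite{Hej}, and Rudnick and Sarnak \cite{RS}, whose auxiliary Hypothesis~H has been proved by Jiang \cite{Jiang}. It says that the normalized zeros have the correlations of large random unitary matrices, for test functions with Fourier support in $\sum_j|\xi_j|<2/m$. Its two-level case gives
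\begin{equation}\label{eq:pair}
\sum_{0\le\gamma\le T}m_\rho\le\Big(m+\frac1{3m}+o(1)\Big)N(T,\pi),
\end{equation}
and hence $Z_{m+1}\gg N$. Gon\c{c}alves, de Laat, and Leijenhorst \cite{GLL} brought in the higher levels and obtained, for instance, $Z_3\ge(0.2997+o(1))N$ when $m=2$. They also found the best constant that nonnegative bandlimited test functions give in \eqref{eq:pair}. This constant exceeds $m$ in every degree, so it says nothing about $Z_m$. Our first result reaches $Z_m$ in all degrees.

\begin{theorem}\label{main}
For each $m\ge2$ there is $\kappa_m>0$ with the following property. If $\pi$ is a unitary cuspidal automorphic representation of $\mathrm{GL}_m/\Q$ and GRH holds for $L(s,\pi)$, then
\[
\liminf_{T\to\infty}\frac{Z_m(T,\pi)}{N(T,\pi)}\ge\kappa_m .
\]
Moreover, there is $\theta_m<1$ such that for fixed $\theta\in(\theta_m,1]$ and large $T$, the interval $[T,T+T^\theta]$ contains $\gg_m T^\theta\log T$ ordinates of zeros with $m_\rho\le m-1$.
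\end{theorem}

For example, a positive proportion of the zeros of every cuspidal $L$-function of degree three are simple or double. Averaging over twists halves the bound on the multiplicity, and this produces simple zeros in degree four.

\begin{theorem}\label{twists}
Let $\pi$ be a unitary cuspidal automorphic representation of $\mathrm{GL}_m/\Q$, where $m\ge2$, and let $k=\max(2,\lceil m/2\rceil)$. Assume GRH for all Dirichlet twists of $L(s,\pi)$. Then
\[
\liminf_{Q\to\infty}\frac{\sum_\chi Z_k(1,\pi\otimes\chi)}{\sum_\chi N(1,\pi\otimes\chi)}\ge\kappa_m'>0,
\]
where $\chi$ runs over the primitive characters of conductor at most $Q$ and $\kappa_m'$ depends only on $m$. In particular, if $m=4$, a positive proportion of these zeros are simple.
\end{theorem}

Neither theorem needs the Ramanujan conjecture or self-duality. We have not computed the constants, and the proof would give very small ones.

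We know of no earlier result giving a positive proportion of zeros with multiplicity below the degree when $m\ge3$. For $m=2$, Theorem~\ref{main} is the statement about simple zeros singled out in \cite{GLL}. The closest earlier work is that of Milinovich and Ng \cite{MN}, who obtained $\gg T(\log T)^{-\ep}$ simple zeros for holomorphic newforms under GRH; for unconditional results see \cite{Booker,CG88,Faveri}. Much more is known in degree one \cite{AF,Lam,Xu}. Simple zeros of Dirichlet twists were treated in degrees at most three, by Levinson's method, by Conrey, Iwaniec, and Soundararajan \cite{CIS} and by Conrey, Kwan, Lin, and Turnage-Butterbaugh \cite{CKLT}. In degree four the family is only as large as the square root of the conductor. This leaves no room for a mollifier whose length is a power of $Q$, and the analogue of \eqref{eq:pair} has the constant $13/6>2$.

Our last result shows that a bound on the multiplicity drawn from the known correlations alone must grow linearly with the degree. We state it on the circle, where the frequency $l$ corresponds to $\xi=l/N$.

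\begin{theorem}\label{model}
Let $w,n\ge1$ be integers and $N=(2w+1)n$. There is a random multiset $\{z_1,\dots,z_N\}$ on the unit circle, all of whose points have multiplicity $w$ or $w+1$, such that
\[
\E\sum_{j_1,\dots,j_r\ \mathrm{distinct}}z_{j_1}^{l_1}\cdots z_{j_r}^{l_r}
\]
has the same value as for the eigenvalues of a Haar distributed matrix in $U(N)$, for all $r$ and all integers $l_i$ with $\sum_i l_i=0$ and $\sum_i|l_i|<2N/(2w+1)$.
\end{theorem}

The case $w=2$ satisfies all the correlation identities known in degree $m\ge5$ and has no simple points. We do not settle whether a single $L$-function of degree three or four has a positive proportion of simple zeros.

The idea behind Theorem~\ref{main} is as follows. Under GRH, $L(s,\pi)^{1/m}$ is analytic to the right of the critical line, so on that line it is built from the nonnegative frequencies $u=\log n/\log T$. On $[0,1)$ their energy can be computed, and it has density proportional to $u^{1/m^2-1}$. Between zeros, the functional equation makes the phase move with speed $1/2$. This forces the first moment of the energy about $u=1/2$ to vanish. If all multiplicities are at least $m$, the fractional power is smooth enough at the zeros for the third moment to vanish as well. The energy then integrates $u(u-\frac12)(u-1)$ to zero. But this cubic is nonnegative on the unknown range $u\ge1$, and its integral over the known range is positive.

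Initial segments of fractional powers were used by Conrey and Ghosh \cite{CG84} to bound moments of $\zeta(s)$ from below, and the first moment relation is close to the idea behind Heath-Brown's upper bounds \cite{HB}. Detecting simple zeros through an imbalance between the two sides of a functional equation is the strategy of \cite{MN}. What we add is the third moment, which is sensitive to multiplicity, and a localization that turns its failure into a positive proportion.

Section~\ref{sec:cubic} contains the cubic inequality, and Section~\ref{sec:reduction} turns it into a criterion involving mean values. In Section~\ref{sec:arith} we connect this criterion with $L$-functions. Theorems~\ref{main} and~\ref{twists} are proved in Sections~\ref{sec:heights} and~\ref{sec:characters}, and Theorem~\ref{model} in Appendix~\ref{sec:model}.

\section{Derivation of a cubic inequality}\label{sec:cubic}

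We use $\ft f(u)=\int_\R f(x)e^{-iux}\,dx$ and write $\check v$ for the inverse transform of $v$.

A \emph{weighted set} is a discrete set of real points $x_j$ with weights $w_j>0$ such that $\sum_j w_j/(1+x_j^2)<\infty$. Given $y\ge1$, put
\[
\beta_j(z)=\frac{z-x_j}{z-x_j+iy},
\qquad
\psi(x)=\sum_j\frac{w_j\,y}{(x-x_j)^2+y^2}.
\]
Let $g$ be a function that is analytic in the upper half-plane, continuous on its closure, and satisfies
\[
|g|=\prod_j|\beta_j|^{w_j},
\qquad
\frac{g'}{g}=\sum_j w_j\frac{\beta_j'}{\beta_j}.
\]
The series converges locally uniformly away from the points $x_j$, so $g$ exists and is unique up to a constant of modulus one. We have $|g|\le1$, and on the real line
\begin{equation}\label{eq:basic}
\im\frac{g'}{g}(x)=\psi(x)\ \ (x\ne x_j),
\qquad
|\psi'(x)|\le\frac{\psi(x)}{y},
\qquad
\psi(x)\le2(1+x^2)\psi(0).
\end{equation}

To localize $g$, fix a real Schwartz function $\omega_1$ with $\|\omega_1\|_2=1$ whose Fourier transform is supported in $[-\frac12,\frac12]$. For $R\ge1$ let
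\[
\omega(x)=R^{-1/2}\omega_1(x/R),
\qquad
\Omega(x)=e^{ix/(2R)}\omega(x).
\]
Then $\ft\Omega$ is supported in $[0,1/R]$, $\|\Omega\|_2=1$, and $\|\Omega'\|_2,\|\omega'\|_2\le1/R$. The product $g\Omega$ lies in the Hardy space $H^2$, so its Fourier transform is supported in $[0,\infty)$.

For $0<\tau\le1/2$ and $0<\eta<1$ define
\[
H(u)=(u-\tfrac12)^3-\tau^2(u-\tfrac12)-4\eta\big(1+(u-\tfrac12)^2\big).
\]

\begin{lemma}\label{lem:cubic}
Suppose that $w_j\ge1$ for all $j$, that $y\ge2/\eta$, and that $R\ge1/\eta$. Then
\[
\frac1{2\pi}\int_0^\infty H(u)\,|\ft{g\Omega}(u)|^2\,du
\le14\int_{|\psi-1/2|>\eta/2}(1+\psi)^3(\omega^2+\omega'^2)\,dx .
\]
\end{lemma}

\begin{proof}
We first check that $g$ is smooth enough. On $\R$ we have $\sum_jw_j|\beta_j'|=\psi$ and $|\beta_j''|\le2|\beta_j'|$. Near $x_j$ the function $g$ is $(x-x_j+i0)^{w_j}$ times an analytic function. Since $w_j\ge1$, it follows that $g'$ is locally absolutely continuous, and that
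\[
|g'|\le\psi,
\qquad
|g''|\le\psi^2+2\psi+\sum_jw_j(w_j-1)|\beta_j|^{w_j-2}|\beta_j'|^2 .
\]
In the last sum, the terms with $w_j\ge2$ or $|x-x_j|\ge1$ add up to at most $2y\psi^2$. Each remaining term has integral $O_y(1)$, and there are $O_y(\psi(x))$ points $x_j$ within distance $2$ of $x$. Hence $\int_x^{x+1}|g''|\ll_y(1+\psi(x))^2$, which grows at most polynomially by \eqref{eq:basic}. Thus $F=e^{-ix/2}g\Omega$ and $F'$ are continuous and rapidly decreasing, and $F''\in L^1(\R)$.

Put
\[
M_r=\frac1{2\pi}\int_0^\infty(u-\tfrac12)^r|\ft{g\Omega}(u)|^2\,du .
\]
Plancherel's theorem gives
\[
M_0=\int|F|^2,\quad M_1=\im\int F'\overline F,\quad M_2=\int|F'|^2,\quad M_3=\im\int F''\overline{F'} .
\]
For the last identity, convolve $F''$ with a Gaussian approximate identity. The right side converges because $F''\in L^1$ and $F'$ is bounded. The left side converges by monotone convergence on $[\frac12,\infty)$ and dominated convergence on $[0,\frac12]$.

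Let $A=|g|\omega$ and $\phi=\psi-\frac12+\frac1{2R}$. By \eqref{eq:basic}, on each component of $\R\setminus\{x_j\}$ we can write $F=Ae^{i\Theta}$ with $\Theta'=\phi$. There we have $\im(F'\overline F)=A^2\phi$, $|F'|^2\ge A'^2$, and
\begin{align*}
\im(F''\overline{F'})&=A'(2A'\phi+A\phi')-A\phi(A''-A\phi^2)\\
&=3A'^2\phi+2AA'\phi'+A^2\phi^3-(AA'\phi)' .
\end{align*}
The function $AA'\phi=\re(F'\overline F)\phi$ is absolutely continuous on all of $\R$ and vanishes at infinity. Therefore
\[
M_3-\tau^2M_1=\int_\R\big(3A'^2\phi+2AA'\phi'+A^2\phi^3-\tau^2A^2\phi\big)\,dx .
\]

Where $|\phi|\le\eta$ we have $\psi\le2$, so $|\phi'|\le\eta$ and the integrand is at most $4\eta(A^2+A'^2)$. This region contributes at most $4\eta(M_0+M_2)$. Elsewhere $|\psi-\frac12|>\eta/2$, and the bounds
\[
|A|\le|\omega|,\qquad|A'|\le\psi|\omega|+|\omega'|,\qquad|\phi|,|\phi'|\le1+\psi
\]
show that the integrand is at most $14(1+\psi)^3(\omega^2+\omega'^2)$.
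\end{proof}

We now choose the parameters. Fix an integer $k\ge2$ and let $\alpha=1/k^2$. Since $\alpha<1$,
\begin{equation}\label{eq:positive}
\int_0^1u(u-\tfrac12)(u-1)\,u^{\alpha-1}\,du=\frac{1-\alpha}{2(\alpha+1)(\alpha+2)(\alpha+3)}>0 .
\end{equation}
The cubic in \eqref{eq:positive} is $H$ with $\tau=1/2$ and $\eta=0$. By continuity we can take $\tau<1/2$ close to $1/2$, then $\lambda'\in(\frac12+\tau,1)$, and then $\eta$ small, so that
\[
H>0\ \text{ on }[\lambda',\infty)
\qquad\text{and}\qquad
\int_0^{\lambda'}H(u)u^{\alpha-1}\,du>0 .
\]
Fix $\lambda\in(\lambda',1)$ and a smooth function $v_0\colon\R\to[0,1]$ that equals $1$ on $[0,\lambda']$ and has support in $(-1,\lambda)$. With $C>\max_{[-1,1]}|H|$, put $v_1=v_0\sqrt{H+C}$ and $v_2=v_0\sqrt C$. Then
\begin{equation}\label{eq:test}
v_1^2-v_2^2\le H\ \text{ on }[0,\infty),
\qquad
\int_0^\infty(v_1^2-v_2^2)\,u^{\alpha-1}\,du>0 .
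\end{equation}
From now on $\tau,\eta,\lambda,v_1,v_2$ are fixed. They depend only on $k$, and $1/2<\lambda<1$.

\section{Reduction to mean values}\label{sec:reduction}

Let $\nu_y$ be the positive measure on $[0,\infty)$ with
\begin{equation}\label{eq:laplace}
\int e^{-ru}\,d\nu_y(u)=\bigg(\frac{(r+y)^2}{r(r+2y)}\bigg)^{\alpha}\qquad(r>0).
\end{equation}
It is the convolution exponential of $\alpha(1-e^{-yu})^2\,du/u$. As $y\to\infty$, the right side of \eqref{eq:laplace} multiplied by $(2/y)^\alpha$ tends to $r^{-\alpha}$. By the continuity theorem for Laplace transforms \cite[XIII.1]{Feller}, the measure $(2/y)^\alpha\nu_y$ converges vaguely to $u^{\alpha-1}du/\Gamma(\alpha)$. So \eqref{eq:test} implies
\begin{equation}\label{eq:signal}
\int(v_1^2-v_2^2)\,d\nu_y\ge1\qquad\text{for all large }y .
\end{equation}

Now consider a random weighted set, depending on a parameter $\LL\to\infty$, with all weights at least $1/k$. Suppose there is $y_0$ such that for every fixed $y\ge y_0$ and $x\in\R$,
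\begin{itemize}
\item[(i)] $\E|(\check v*g)(x)|^2\to e^{-y}\int v^2\,d\nu_y$ for $v=v_1,v_2$;
\item[(ii)] $\limsup\E(1+\psi(x))^6\le4^6$;
\item[(iii)] $\limsup\Prob\big(|\psi(x)-\frac12|>\eta/4\big)\le e^{-4y}$.
\end{itemize}
Let $\psi_-$ be the part of $\psi$ that comes from the points with $w_j<1$.

\begin{lemma}\label{lem:criterion}
There are $y\ge y_0$ and $\ep>0$, depending only on $k$ and $y_0$, such that
\[
\liminf_{\LL\to\infty}\Prob\big(\psi_-(0)>\ep\big)\ge\ep .
\]
\end{lemma}

\begin{proof}
We will choose $y$, then $R$, then $\ep$. Suppose that $\Prob(\psi_-(0)>\ep)<\ep$ along a sequence of values of $\LL$, and take all limits along this sequence. We write $o_\ep(1)$ for a quantity that tends to $0$ with $\ep$, at a rate depending only on $k$, $y$, and $R$. Consider
\[
J(g)=\|\check v_1*(g\Omega)\|_2^2-\|\check v_2*(g\Omega)\|_2^2
=\frac1{2\pi}\int_0^\infty(v_1^2-v_2^2)\,|\ft{g\Omega}|^2\,du .
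\]
Since $|g|\le1$, Minkowski's inequality gives
\[
\|\check v*(g\Omega)-\Omega\,(\check v*g)\|_2\le\|\Omega'\|_2\int_\R|x\check v(x)|\,dx\ll_k1/R .
\]
By (i), bounded convergence, and \eqref{eq:signal}, we obtain for large $y$ that
\begin{equation}\label{eq:lower}
\liminf\E J(g)\ge e^{-y}-O_k(1/R).
\end{equation}

Raise the weights to $\tilde w_j=\max(w_j,1)$, and let $\tilde g$ and $\tilde\psi$ be the corresponding functions. Then $\tilde\psi\le k\psi$ and $0\le\tilde\psi-\psi\le k\psi_-$. Also $\tilde g=gG$, where $G$ is attached to the weights $\tilde w_j-w_j$.

Fix $M>0$ and suppose that $\psi_-(0)\le\ep$. Every point with $w_j<1$ satisfies $y/(x_j^2+y^2)\le k\ep$, so $|x_j|\ge2M+y$ once $\ep$ is small. It follows that
\[
0\le-\log|G(0)|\le ky\ep,
\qquad
|G'/G|\le8k\ep\ \text{ on }[-M,M].
\]
We may assume $G(0)>0$, because $J$ ignores constants of modulus one. Since $M$ is arbitrary and $|G|\le1$, we get $\|(\tilde g-g)\Omega\|_2=o_\ep(1)$ on this event. On the complementary event, which has probability less than $\ep$, we use $J\ll_k1$. Hence
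\begin{equation}\label{eq:compare}
\E|J(\tilde g)-J(g)|=o_\ep(1).
\end{equation}

By \eqref{eq:test}, Lemma~\ref{lem:cubic}, and the Cauchy--Schwarz inequality,
\[
\E J(\tilde g)\le14k^3\int_\R\big(\E(1+\psi(x))^6\big)^{1/2}\,
\Prob\big(|\tilde\psi(x)-\tfrac12|>\eta/2\big)^{1/2}(\omega^2+\omega'^2)\,dx .
\]
The event in this integral implies that $|\psi(x)-\frac12|>\eta/4$ or $k\psi_-(x)>\eta/4$. By \eqref{eq:basic}, the second possibility has probability less than $\ep$ whenever $8k(1+x^2)\ep\le\eta$. By \eqref{eq:basic} and (ii) at $x=0$, the integrand is $O((1+x^2)^3(\omega^2+\omega'^2))$ for large $\LL$. We may therefore take the upper limit inside the integral, and (ii) and (iii) give
\begin{equation}\label{eq:upper}
\limsup\E J(\tilde g)\le O_k(e^{-2y})+o_\ep(1).
\end{equation}

Together, \eqref{eq:lower}, \eqref{eq:compare}, and \eqref{eq:upper} give
\[
e^{-y}\le O_k(e^{-2y})+O_k(1/R)+o_\ep(1).
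\]
This is false if we take $y$ large, then $R$ large, and then $\ep$ small.
\end{proof}

\section{Fractional powers of \texorpdfstring{$L$}{L}-functions}\label{sec:arith}

Write $-L'/L(s,\pi)=\sum_n\Lambda(n)a(n)n^{-s}$ and $\vartheta=1/(m^2+1)$. At every place, ramified or not, the local parameters satisfy the bounds of \cite{LRS,MS}. These give $|a(p^j)|\le mp^{j(1/2-\vartheta)}$ and put all poles of the gamma factor in $\re s\le\frac12-\vartheta$. The same holds for all twists of $\pi$.

We need the following consequence of Rankin--Selberg theory. It follows from \cite{Jiang,RS}, but a simple form of the power sieve used in \cite{Jiang} is enough, so we include a proof.

\begin{lemma}\label{lem:variance}
The series $S(\sigma)=\sum_n\Lambda(n)^2|a(n)|^2n^{-1-\sigma}$ converges for $\sigma>0$, and $S(\sigma)\sim\sigma^{-2}$ as $\sigma\to0^+$.
\end{lemma}

\begin{proof}
Any finite set of primes contributes $O(1)$ to the series below. Apart from such a set, $\sum_n\Lambda(n)|a(n)|^2\chi(n)n^{-s}$ is minus the logarithmic derivative of $L(s,(\pi\otimes\chi)\times\tilde\pi)$. This Euler product converges absolutely for $\re s>1$ and continues meromorphically. It has a simple pole at $s=1$ if $\pi\otimes\chi\simeq\pi$, and is holomorphic there otherwise; see \cite[Section~2]{RS}. Thus the real part of the series at $s=1+\sigma$ is $1/\sigma+O(1)$ in the first case, and is bounded above as $\sigma\to0^+$ in the second.

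Fix $j\ge2$, and choose $r$ primes congruent to $1$ modulo $j$ at which $\pi$ is unramified. Modulo their product there are $j^r$ characters with $\chi^j=1$. Comparing ramification shows that only the principal one satisfies $\pi\otimes\chi\simeq\pi$. The average of these characters is nonnegative, and it equals $1$ at $j$th powers coprime to the modulus. Hence
\[
\sum_p\frac{|a(p^j)|^2\log p}{p^{j(1+\sigma)}}\le\frac{j^{-r}}{\sigma}+O_{\pi,j,r}(1).
\]
Here $r$ is arbitrary, and the terms with $j>1/\vartheta$ have bounded sum. So the higher prime powers contribute $o(1/\sigma)$ to $\sum_n\Lambda(n)|a(n)|^2n^{-1-\sigma}$.

Differentiating the Laurent expansion at $s=1$ gives
\[
\sum_n\Lambda(n)(\log n)|a(n)|^2n^{-1-\sigma}\sim\sigma^{-2}.
\]
Since $\log n\le2n^{\sigma/2}/\sigma$, the higher prime powers contribute $o(\sigma^{-2})$ both to this sum and to $S(\sigma)$. On primes the two sums agree.
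\end{proof}

From here on $y$ is fixed, $\LL\to\infty$, and $\delta=y/\LL$. Error terms may depend on $\pi$, $k$, and $y$ unless we indicate otherwise. Define multiplicative coefficients $b(n)$ by
\[
\bigg(\frac{L(s,\pi)}{L(s+\delta,\pi)}\bigg)^{1/k}
=\exp\bigg(\sum_{n\ge2}\frac{h(n)}{n^s}\bigg)=\sum_{n\ge1}\frac{b(n)}{n^s},
\qquad
h(n)=\frac{\Lambda(n)a(n)(1-n^{-\delta})}{k\log n}.
\]
Put $B_p=\sum_{j\ge1}|a(p^j)|p^{-j/2}\ll_mp^{-\vartheta}$. Then
\begin{equation}\label{eq:local}
\sum_{j\ge1}\frac{|h(p^j)|+|b(p^j)|}{p^{j/2}}\ll_m\min(1,\delta\log p)\,B_p\ll_m\delta .
\end{equation}

\begin{lemma}\label{lem:coefficients}
For every $r>0$, the sum $\sum_n|b(n)|^2n^{-1-r/\LL}$ tends to the right side of \eqref{eq:laplace}. Consequently, for $v=v_1,v_2$,
\[
\sum_n\frac{|b(n)|^2}{n}\,v\Big(\frac{\log n}{\LL}\Big)^2\to\int v^2\,d\nu_y .
\]
\end{lemma}

\begin{proof}
Let $f_p(z)=\sum_{j\ge1}h(p^j)p^{-j(1+r/\LL)/2}z^j$. By Parseval's identity, the Euler factor at $p$ of the first sum is the mean of $\exp(2\re f_p)$ on the unit circle. Both $f_p$ and $f_p^2$ have mean zero, and $f_p\ll\delta$ by \eqref{eq:local}. So the logarithm of this factor is $1+O(\delta)$ times the mean of $|f_p|^2$. By Lemma~\ref{lem:variance}, the sum of these means over $p$ is
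\[
\sum_n\frac{|h(n)|^2}{n^{1+r/\LL}}
=\alpha\int_0^\delta\!\!\int_0^\delta S\Big(\frac r\LL+\sigma_1+\sigma_2\Big)\,d\sigma_1d\sigma_2
\to\alpha\log\frac{(r+y)^2}{r(r+2y)} .
\]
The second assertion follows from the continuity theorem for Laplace transforms.
\end{proof}

Let $\chi$ be a character modulo $q$, where $\log q\ll\LL$. We write $\pi\otimes\chi$ for the twist by the primitive character inducing $\chi$. Let $\fq_\chi$ be its conductor, which satisfies $\fq_\chi\ll_\pi q^m$ \cite{BH}. Let $\xi_\chi(s)=\Phi_\chi(s)L(s,\pi\otimes\chi)$ be the completed $L$-function, where $\Phi_\chi$ is $\fq_\chi^{s/2}$ times the gamma factor. We assume GRH for it.

Given $t\in\R$, form the weighted set with points $(t-\gamma)\LL$ and weights $m_\rho/k$, where $\rho$ runs over the distinct zeros of $\xi_\chi$. Use the variable
\[
s=s(z)=\tfrac12+it-iz/\LL .
\]
The identity $\re\,\xi_\chi'/\xi_\chi(s)=\sum_\rho m_\rho\re\,(s-\rho)^{-1}$ \cite[Theorem~5.6]{IK} shows that
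\[
g(z)=\bigg(\frac{\xi_\chi(s)}{\xi_\chi(s+\delta)}\bigg)^{1/k},
\qquad
\psi(x)=\frac1{k\LL}\re\frac{\xi_\chi'}{\xi_\chi}\big(s(x)+\delta\big).
\]
For $1/2\le\re s\le4$, Stirling's formula gives
\begin{equation}\label{eq:stirling}
\frac{\Phi_\chi'}{\Phi_\chi}(s)=k\LL\,c_\chi(\im s)+O(1),
\qquad
c_\chi(t)=\frac{\log\fq_\chi+m\log(2+|t|)}{2k\LL}.
\end{equation}

Let $D_\chi(s)=\sum_nb(n)\chi(n)n^{-s}$. It agrees with $(L(s,\pi\otimes\chi)/L(s+\delta,\pi\otimes\chi))^{1/k}$ except for the Euler factors at $p\mid q$. The product of those factors is $1+o(1)$ on $\re s\ge1/2$, by \eqref{eq:local} for the twist and
\begin{equation}\label{eq:badprimes}
\sum_{p\mid q}p^{-\vartheta}\log p=o(\LL).
\end{equation}
Hence $D_\chi$ is analytic in $\re s>1/2$ and continuous on the closure. Uniformly in $\chi$, $t$, and $1/2\le\re s\le3$, we have
\begin{equation}\label{eq:gD}
g(z)=\exp\big(-y\,c_\chi(\im s)+o(1)\big)D_\chi(s).
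\end{equation}
Since $|g|\le1$, it follows that in the same region
\begin{equation}\label{eq:Dbound}
D_\chi(s)\ll(2+|\im s|)^{m\delta}.
\end{equation}

We now let the pair $(\chi,t)$ be random, with $\log q+\log(2+|t|)\ll\LL$. We call it \emph{admissible} if GRH holds for every twist that occurs and
\begin{itemize}
\item[(a)] $c_\chi(t)\le\frac12+o(1)$ uniformly, and $c_\chi(t)\to\frac12$ in probability;
\item[(b)] for large $\LL$ and all complex numbers $e_n$,
\[
\E\,\Big|\sum_{n\le e^{\LL/4}}e_n\chi(n)n^{-it}\Big|^2\le2\sum_n|e_n|^2;
\]
\item[(c)] for fixed $y$ and $x$, and for $v=v_1,v_2$,
\[
\E\,\bigg|\sum_n\frac{b(n)\chi(n)}{n^{s(x)}}\,v\Big(\frac{\log n}\LL\Big)\bigg|^2
=\sum_n\frac{|b(n)|^2}n\,v\Big(\frac{\log n}\LL\Big)^2+o(1).
\]
\end{itemize}

\begin{lemma}\label{lem:admissible}
There are $y\ge1$ and $\ep>0$, depending only on $m$ and $k$, with the following property. Suppose $(\chi,t)$ is admissible and $t$ is uniform on an interval $I$ of length at least $1$. Then, with probability at least $\ep-o(1)$,
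\begin{equation}\label{eq:detect}
\sum_{\gamma\in I,\ m_\rho<k}\frac{y}{\LL^2(t-\gamma)^2+y^2}\ge\frac\ep2,
\end{equation}
where the sum is over distinct zeros of $L(s,\pi\otimes\chi)$.
\end{lemma}

\begin{proof}
We verify (i), (ii), and (iii), with $y_0$ depending only on $m$ and $k$.

For real $z$ we have $c_\chi(t-z/\LL)-c_\chi(t)\ll\log(2+|z|)/\LL$. Thus \eqref{eq:gD} and $|g|\le1$ give
\[
g(z)=e^{-yc_\chi(t)}D_\chi(s(z))+o(2+|z|).
\]
Integrate this against $\check v(x-z)$. The function $\check v$ is entire and decreases rapidly in horizontal strips. By \eqref{eq:Dbound} we may move the integral of the main term to $\re s=3$ and integrate termwise. For fixed $x$ we find, uniformly in $(\chi,t)$,
\[
(\check v*g)(x)=e^{-yc_\chi(t)}\sum_n\frac{b(n)\chi(n)}{n^{s(x)}}\,v\Big(\frac{\log n}\LL\Big)+o(1).
\]
The left side is bounded, and hence so is the Dirichlet polynomial. By (a), we may replace $c_\chi(t)$ by $1/2$ in the mean square. Now (i) follows from (c) and Lemma~\ref{lem:coefficients}.

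For (ii) and (iii) we use Selberg's formula \cite[Theorem~14.20]{Tit}, whose proof by a contour shift applies to $L(s)=L(s,\pi\otimes\chi)$. It reads
\[
\frac{L'}{L}(s)=-\sum_{n\le Y^2}\frac{\Lambda(n)a_{\pi\otimes\chi}(n)\kappa(n)}{n^s}
+\frac1{\log Y}\sum_\rho\frac{Y^{\rho-s}-Y^{2(\rho-s)}}{(s-\rho)^2}.
\]
Here $\kappa(n)=\min(1,2-\log n/\log Y)$, and $\rho$ runs with multiplicity over all zeros, including the trivial ones. Apply this at $s(x)+\delta$ with $Y=\exp(40/(\eta\delta))$. The trivial zeros contribute $O(1)$. The nontrivial zeros contribute at most
\[
\frac2{\delta\log Y}\sum_\rho\frac{\delta}{|s(x)+\delta-\rho|^2}=\frac{\eta}{20}\,k\LL\,\psi(x)
\]
in absolute value. With \eqref{eq:stirling} and \eqref{eq:badprimes}, we obtain
\[
|\psi(x)-c_\chi(t)+\re P|\le\frac\eta{20}\psi(x)+o(1),
\qquad
P=\frac1{k\LL}\sum_{n\le Y^2}\frac{\Lambda(n)a(n)\chi(n)\kappa(n)}{n^{s(x)+\delta}} .
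\]
By (a), this implies for large $\LL$ that
\begin{equation}\label{eq:psiP}
\psi(x)\le1+2|P|,
\qquad
\Prob\big(|\psi(x)-\tfrac12|>\eta/4\big)\le\Prob\big(|P|>\eta/10\big)+o(1).
\end{equation}

Let $r=\lfloor\eta y/320\rfloor$, so that $P^r$ has length at most $e^{\LL/4}$. By (b), $\E|P|^{2r}$ is at most twice the same moment with the numbers $\chi(p)p^{-it}$ replaced by independent variables that are uniform on the unit circle. In that model, $P$ is a sum over $p$ of independent variables $P_p$ of mean zero. We bound $P_p$ by using Cauchy--Schwarz on the powers $p^j$ with $j\le1/\vartheta$ and the pointwise bound on the rest. Lemma~\ref{lem:variance} then gives, for large $\LL$,
\[
\sum_p\sup|P_p|^2\ll_m\frac{S(2\delta)+1}{\LL^2}\ll_m\frac1{y^2}.
\]
By Khintchine's inequality for bounded independent variables,
\[
\E|P|^{2r}\le2(C_mr/y^2)^r\le2(C_m/y)^r .
\]
If $y\ge y_0(m,k)$, this gives $\E|P|^6\le1$ and $\Prob(|P|>\eta/10)\le e^{-4y}$. So (ii) and (iii) follow from \eqref{eq:psiP}.

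Take $y$ and $\ep$ from Lemma~\ref{lem:criterion}. With probability $1-o(1)$, the point $t$ has distance at least $\LL^{-1/4}$ from the ends of $I$. A unit interval at distance $u$ from $t$ contains $O(\LL+\log(2+u))$ ordinates \cite[Proposition~5.7]{IK}. On this event, the zeros with $\gamma\notin I$ therefore contribute $O(\LL^{-1/2})$ to $\psi_-(0)$. All weights occurring in $\psi_-$ are less than $1$, so \eqref{eq:detect} follows.
\end{proof}

\section{Averaging using heights}\label{sec:heights}

We prove Theorem~\ref{main}. Take $k=m$, $\LL=\log T$, and $\theta_m=\lambda$. Let $\chi$ be the character modulo $1$, and let $t$ be uniform on $I=[T,T+T^\theta]$, where $\lambda<\theta\le1$. Condition (a) is immediate. The mean value theorem \cite[Theorem~9.1]{IK} states that
\[
\frac1{|I|}\int_I\Big|\sum_{n\le X}e_nn^{-it}\Big|^2dt=\big(1+O(X/|I|)\big)\sum_{n\le X}|e_n|^2 .
\]
With $X=T^{1/4}$ this gives (b). With $X=T^\lambda$ and Lemma~\ref{lem:coefficients}, it gives (c).

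By Lemma~\ref{lem:admissible}, the left side of \eqref{eq:detect} has expectation at least $\ep^2/4$ for large $T$. Each zero contributes at most $\pi/(\LL|I|)$ to this expectation. Hence $I$ contains at least
\[
\frac{\ep^2}{4\pi}\,T^\theta\log T
\]
distinct ordinates of zeros with $m_\rho<m$. This is the second assertion of the theorem, and the case $\theta=1$ implies the first.

\section{Averaging using characters}\label{sec:characters}

We prove Theorem~\ref{twists}. Take $k=\max(2,\lceil m/2\rceil)$ and $\LL=(m/k)\log Q\le2\log Q$. Fix a nonzero smooth function $W\ge0$ supported in $[\frac12,1]$. Choose $q$ with probability proportional to $W(q/Q)$, and then choose $\chi$ uniformly among all characters modulo $q$. Independently, choose $t$ uniformly in $I=[0,1]$.

Let $q^*$ be the conductor of $\chi$. We have $\Prob(r\mid q)\ll1/r$, and at most $\varphi(q/r)\le\varphi(q)/\varphi(r)$ characters modulo $q$ have conductor $q/r$. Also $\E(q/\varphi(q))\ll1$. So for $K\ge2$,
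\begin{equation}\label{eq:typical}
\Prob\big(q^*<Q/K\ \text{ or }\ q/\varphi(q)>K\big)\ll1/K,
\end{equation}
with a constant depending only on $W$. At a prime where $\pi$ is unramified, $\fq_\chi$ and $(q^*)^m$ have the same valuation. The part of $q$ composed of the remaining primes is bounded in probability. Together with $\fq_\chi\ll q^m$, this proves (a). Condition (b) follows from orthogonality, because $e^{\LL/4}\le Q^{1/2}<q$.

The polynomials in (c) have length $X=e^{\lambda\LL}\le Q^{2\lambda}$. We treat them by passing to the complementary divisor, as in the asymptotic large sieve \cite{ALS} and its use under GRH in \cite{CLLR}.

\begin{lemma}\label{lem:sieve}
Condition \textup{(c)} holds.
\end{lemma}

\begin{proof}
We fix $t$, and all estimates will be uniform for $t\in[0,1]$. Put $U(u)=v(u/\LL)e^{-i(t-x/\LL)u}$. Each derivative of $U$ is bounded independently of $\LL$. By orthogonality, the mean square in (c) multiplied by $\sum_qW(q/Q)\asymp Q$ equals
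\[
\sum_qW\Big(\frac qQ\Big)\sum_{\substack{n\equiv n'\ (\mathrm{mod}\ q)\\(n,q)=1}}
\frac{b(n)\overline{b(n')}}{\sqrt{nn'}}\,U(\log n)\overline{U(\log n')} .
\]
On the diagonal $n=n'$, removing the condition $(n,q)=1$ changes the inner sum by
\[
\ll\sum_{p\mid q}\sum_{j\ge1}\frac{|b(p^j)|^2}{p^j}\sum_n\frac{|b(n)|^2}{n^{1+1/\LL}}=o(1),
\]
by \eqref{eq:local}, \eqref{eq:badprimes}, and Lemma~\ref{lem:coefficients}. So the diagonal gives the main term. We must show that the sum $\mathcal O$ of the terms with $n\ne n'$ is $o(Q)$.

Write $|n-n'|=q\ell$ and detect $(n,q)=1$ with the M\"obius function. Since $d\mid q$ means $d\ell\mid n-n'$, we get
\[
\mathcal O=\sum_{\ell\le2X/Q}\sum_d\mu(d)
\sum_{\substack{d\mid n\\ n\equiv n'\ (\mathrm{mod}\ d\ell)}}
\frac{b(n)\overline{b(n')}}{\sqrt{nn'}}\,V_\ell(\log n,\log n'),
\]
where
\[
V_\ell(u,u')=U(u)\overline{U(u')}\,W\bigg(\frac{|e^u-e^{u'}|}{\ell Q}\bigg).
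\]
Sort the terms by $f=(n,d\ell)$, so that $d\mid f$, $f\mid d\ell$, and $f\le X$. Put $r=d\ell/f$, $n=fn_1$, and $n'=fn_2$. The remaining conditions are $(n_1,r)=1$ and $n_1\equiv n_2\pmod r$. We detect them by averaging $\chi'(n_1)\overline{\chi'(n_2)}$ over the characters $\chi'$ modulo $r$. This leads to the series
\[
E(s)=\sum_{n\ge1}\frac{b(fn)\chi'(n)}{(fn)^s}
=D_{\chi''}(s)\sum_{n\mid f^\infty}\frac{b(fn)\chi'(n)}{(fn)^s},
\]
where $\chi''$ is the character modulo $rf$ induced by $\chi'$. We have $\log(rf)\ll\LL$. So \eqref{eq:local} and \eqref{eq:Dbound} give, for $1/2\le\re s\le3$,
\begin{equation}\label{eq:Ebound}
E(s)\ll B(f)(2+|\im s|)^{m\delta},
\qquad
B(f)=\prod_{p\mid f}C_mB_p .
\end{equation}

Next we separate the variables. Use a smooth partition of unity to write $V_\ell$ on $[0,\infty)^2$ as a sum of $O(\LL^2)$ pieces $V$, each supported in a square of side $2$. For one such piece, let $Z$ be the largest value of $\max(e^u,e^{u'})$ on the square, and let $\Delta=\max(1,Z/(\ell Q))\ll X$. In the coordinates $u$ and $w=u'-u$, the piece is supported on a set of area $O(1/\Delta)$ and satisfies $\partial_u^i\partial_w^jV\ll_{i,j}\Delta^j$. Integrating by parts twice in each of these variables shows, for fixed $0<\sigma<1/2$, that
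\[
\iint|\ft V(t_1,t_2)|\,(2+|t_1|+|t_2|)^{\sigma}\,dt_1dt_2\ll X^{\sigma}.
\]
Apply Mellin inversion on the lines $\re s=3$ and move both contours to $\re s=1/2$. This is allowed by \eqref{eq:Ebound}, since $V$ is smooth and compactly supported. The sum over $n_1$ and $n_2$ for this piece becomes
\[
\frac1{4\pi^2}\iint\ft V(t_1,t_2)\,E(\tfrac12-it_1)\overline{E(\tfrac12+it_2)}\,dt_1dt_2\ll X^{\sigma}B(f)^2 .
\]

For each $f$ there are $O(X^\sigma)$ choices of $d\mid f$. Moreover,
\[
B_p^2\ll_m\sum_{j\le1/\vartheta}\frac{|a(p^j)|^2}{p^j}+\frac1{p^2},
\]
so $\sum_pB_p^2p^{-\sigma}$ converges by Lemma~\ref{lem:variance}. Therefore
\[
\sum_{f\le X}B(f)^2\le X^\sigma\prod_p\big(1+O_\sigma(B_p^2p^{-\sigma})\big)\ll X^\sigma .
\]
Summing over the pieces and over $d$, $f$, and $\ell$, we find $\mathcal O\ll\LL^2X^{1+3\sigma}/Q$. Since $X\le Q^{2\lambda}$ and $\lambda<1$, this is $o(Q)$ for small $\sigma$.
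\end{proof}

Thus $(\chi,t)$ is admissible, and Lemma~\ref{lem:admissible} applies. Choose $K$, depending only on $m$, so that the event in \eqref{eq:typical} has probability at most $\ep/4$. Let $\mathcal G$ be its complement. For large $Q$, the left side of \eqref{eq:detect} multiplied by the indicator of $\mathcal G$ has expectation at least $\ep^2/4$.

A primitive character that occurs on $\mathcal G$ arises from at most $K$ moduli $q$, each time with probability $O(K/Q^2)$. Each of its zeros contributes at most $\pi/\LL$ to the average over $t$. Hence
\[
\frac{\ep^2}4\ll\frac{K^2}{Q^2\LL}\sum_\chi Z_k(1,\pi\otimes\chi),
\]
where the sum is over primitive characters of conductor at most $Q$ and the constant depends only on $W$. On the other hand, $\sum_\chi N(1,\pi\otimes\chi)\ll_mQ^2\log Q$ for large $Q$, by \cite[Proposition~5.7]{IK}. Theorem~\ref{twists} follows.

\appendix

\section{A lattice model with large multiplicities}\label{sec:model}

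We prove Theorem~\ref{model} by adding a fixed background to the half-filled lattice model of Lagarias and Rodgers \cite{LR} and Tao \cite{Tao}. The moment computation is that of Diaconis and Shahshahani \cite{DS}.

Choose an $n$-element subset $Y$ of the $2n$th roots of unity with probability $|\Delta(Y)|^2/(2n)^n$, where $\Delta$ is the Vandermonde determinant. Let the multiset consist of $Y$ together with $w$ copies of every $2n$th root of unity. It has $N$ points, and each has multiplicity $w$ or $w+1$.

For a partition $\mu$ of size less than $n$, the Schur function $s_\mu$ satisfies
\[
s_\mu(Y)\Delta(Y)=\det\big(z^{\mu_i+n-i}\big)_{1\le i\le n,\ z\in Y},
\]
and all the exponents lie in $[0,2n)$. Monomials with these exponents are orthogonal on the $2n$th roots of unity. The Cauchy--Binet formula therefore shows that the probabilities above add up to $1$, and that the functions $s_\mu(Y)$ with $|\mu|<n$ are orthonormal. The same Schur functions are orthonormal on $U(N)$, since they are distinct irreducible characters.

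Let $p_l=\sum_jz_j^l$. Then $p_0=N$ and $p_{-l}=\overline{p_l}$, and for $0<l<n$ the background contributes nothing to $p_l$. Expanding products of power sums in Schur functions, we see that $\E(p_{l_1}\cdots p_{l_r})$ agrees with its value for $U(N)$ whenever $\sum_il_i=0$ and $\sum_i|l_i|<2n$.

By inclusion and exclusion, the sum over distinct indices in Theorem~\ref{model} is a fixed linear combination of products of power sums. Their indices are obtained by adding the $l_i$ within the blocks of a set partition. This preserves $\sum_il_i$ and does not increase $\sum_i|l_i|$. Since $2n=2N/(2w+1)$, the theorem follows.

\end{document}
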